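\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\maps}[1]{\mathop{\overset{#1}\longrightarrow}}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cyl}{\operatorname{Cyl}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{probl}[thm]{Problem}

\title[Coarse equivalences and uniform homeomorphisms]{Coarse equivalences and uniform homeomorphisms of superreflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the coarse and uniform classifications coincide on a large class of superreflexive spaces, which includes all separable infinite-dimensional subspaces of superreflexive Banach lattices. Every coarse equivalence between such a space and another Banach space is at bounded distance from a uniform homeomorphism, and every coarse embedding of a Banach space into it is at bounded distance from a uniform embedding. For arbitrary superreflexive spaces, the first statement holds after taking the product with a ball.
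\end{abstract}

\maketitle

\section{Introduction}

A uniformly continuous map between Banach spaces is Lipschitz for large distances, so the uniform structure of a Banach space determines its large scale geometry. Our subject is the converse. We use the coefficients of C. Rosendal \cite{separation} to fix the terminology. All Banach spaces are real.

\begin{defi}
For a possibly discontinuous map $M\maps\phi M'$ between metric spaces, let
$$
\om_\phi(t)=\sup_{d(x,y)\leqslant t}d(\phi x,\phi y),\qquad \om(\phi)=\inf_{t>0}\om_\phi(t),\qquad \kappa(\phi)=\sup_{t<\infty}\;\inf_{d(x,y)\geqslant t}d(\phi x,\phi y).
$$
Two maps are {\em close} if the uniform distance between them is finite. Suppose $M$ and $M'$ are convex subsets of Banach spaces and $\om(\phi)<\infty$. Then $\phi$ is a {\em coarse embedding} if $\kappa(\phi)=\infty$. It is a {\em coarse equivalence} if there is $M'\maps\psi M$ with $\om(\psi)<\infty$ so that $\psi\phi$ and $\phi\psi$ are close to the identity maps.
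\end{defi}

Two Banach spaces are coarsely equivalent exactly when they have Lipschitz equivalent nets. Whether this makes them uniformly homeomorphic was a basic question of the nonlinear theory (see \cite{BL,survey}) until N. J. Kalton \cite{uniform} found a non-reflexive counterexample. In the positive direction, the results known to us go through linear rigidity, as for $\ell_p$ with $1<p<\infty$ \cite{JLS}. That route is not available in general, because uniformly homeomorphic superreflexive spaces need not be isomorphic \cite{AL,JLS}.

Our main theorem gives a positive answer for a wide class of spaces. Nothing is assumed about the second space, and the homeomorphism is found near the given map.

\begin{thm}\label{main}
Let $X$ be an infinite-dimensional superreflexive Banach space satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] The unit ball $B_X$ uniformly embeds into $\ell_2$, and $X$ contains an unconditional basic sequence.
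\item[(b)] $X$ is isomorphic to $\ell_q(X)$ for some $1<q<\infty$.
\end{enumerate}
Then every coarse equivalence from $X$ to a Banach space $Y$ is close to a uniform homeomorphism of $X$ onto $Y$. In particular, a Banach space is coarsely equivalent to $X$ if and only if it is uniformly homeomorphic to $X$.
\end{thm}

Condition (a) holds for all separable infinite-dimensional subspaces of superreflexive Banach lattices and for the Schatten classes $S_p$, $1<p<\infty$ (Example \ref{classical}). To our knowledge, the first assertion is new even when $X=Y=\ell_2$. Without (a) or (b), we still obtain a description of coarse equivalence in the uniform category.

\begin{thm}\label{stable}
Let $X$ be any superreflexive Banach space and $B$ the unit ball of $\ell_2(X)$. If $X\maps\phi Y$ is a coarse equivalence with a Banach space $Y$, then $\phi\times\id_B$ is close to a uniform homeomorphism of $X\times B$ onto $Y\times B$. Hence $X$ and $Y$ are coarsely equivalent if and only if $X\times B$ and $Y\times B$ are uniformly homeomorphic.
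\end{thm}

The parallel question for embeddings is the one that motivates \cite{separation}; see also \cite{BaL}. Coarse and uniform embeddability agree when the target is a Hilbert space \cite{randrianarivony}. When $E\oplus E$ embeds isomorphically into the target $E$, uniform embeddability implies coarse embeddability \cite[Theorem 1.16]{book}. In the other direction, B. Braga \cite{braga} showed that a coarse embedding into a minimal space may be replaced by one that is continuous and has a uniformly continuous inverse. One step in the proof of Theorem \ref{main} yields the following, where under (a) no copy of $E\oplus E$ in $E$ is needed.

\begin{thm}\label{embed}
Let $E$ satisfy the hypotheses of Theorem \ref{main}. Then every coarse embedding of a Banach space into $E$ is close to a map that is both a uniform and a coarse embedding.
\end{thm}

The proofs carry ideas from infinite-dimensional topology over to the uniform category. Theorem \ref{main} is an analogue of the $\alpha$-approximation theorems of S. Ferry and T. A. Chapman \cite{ferry,CF}. The absorption property on which it rests is modelled on H. Toru\'nczyk's discrete approximation property \cite{torunczyk}. We verify that property with partitions of unity like those of Kalton \cite{holder} and the homeomorphisms of E. Odell and T. Schlumprecht \cite{OS}. The main difficulty is to pass from errors that are merely bounded to errors that are small. We overcome it with an Eilenberg swindle, performed by the sliding moves of simple homotopy theory \cite{cohen}, together with a lemma in the spirit of J. E. West's work on mapping cylinders \cite{west}. Only five cylinders are attached, and this is what preserves uniform continuity. The homeomorphism then arises from an approximate intertwining, as in G. A. Elliott's work on $C^*$-algebras \cite{elliott}. No theorem on infinite-dimensional manifolds is used.

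\section{Proofs}

Throughout, a {\em homotopy} is a uniformly continuous map on $M\times[0,1]$. Finite products carry the maximum metric unless we say otherwise, and $\N=\{0,1,2,\ldots\}$ has the discrete metric. A map $u$ between metric spaces is {\em $\eta$-injective} if, for some $\gamma>0$,
$$
d(ux,uy)\leqslant\gamma\;\Rightarrow\; d(x,y)\leqslant\eta .
$$
So a uniform embedding is a uniformly continuous map that is $\eta$-injective for all $\eta>0$. We use two classical facts \cite{BL}: superreflexive spaces have equivalent uniformly convex norms (Enflo), and a space coarsely equivalent to a superreflexive space is superreflexive (Ribe). Renorming does not affect the three theorems.

\subsection*{Uniform convexity}
The first lemma is a variant of the classical argument with Chebyshev centres, for which see \cite[Chapter 1]{BL}.

\begin{lemme}\label{centres}
Let $V$ be a non-empty closed convex subset of a uniformly convex space $Z$ and let $M$ be a metric space.
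\begin{enumerate}
\item If $M\maps\phi V$ and $t>0$ satisfy $\om_\phi(t)<\infty$, there is a uniformly continuous $M\maps fV$ with $\norm{f-\phi}_\infty\leqslant\om_\phi(t)$.
\item If $V$ is bounded, every uniformly continuous map from a subset of $M$ into $V$ has a uniformly continuous extension $M\to V$.
\item The nearest point map $P_V$ is uniformly continuous on $\{z: d(z,V)\leqslant R\}$ for every $R$.
\end{enumerate}
\end{lemme}

\begin{proof}
Fix $R$ and consider the functions on $V$ of the form $\Phi(y)=\sup_i(\norm{y-y_i}-r_i)$, where $0\leqslant r_i\leqslant R$ and $\inf\Phi\leqslant R$. Suppose $\Phi(y),\Phi(y')\leqslant\mu\leqslant R+1$ and $\norm{y-y'}\geqslant\eta$. The ball about $y_i$ of radius $\mu+r_i$ contains $y$ and $y'$, so its radius lies in $[\eta/2,2R+1]$. With $\delta_Z$ the modulus of convexity, we get
$$
\Phi\Big(\frac{y+y'}2\Big)\leqslant\mu-\frac\eta2\,\delta_Z\Big(\frac\eta{2R+1}\Big).
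$$
Thus the diameter of $\{\Phi\leqslant\inf\Phi+\beta\}$ tends to $0$ with $\beta$, at a rate depending only on $R$ and $Z$. It follows that $\Phi$ has a unique minimiser, which is a uniformly continuous function of $\Phi$ for the uniform distance. In each case, we send $x$ to the minimiser of a suitable $\Phi_x$.

For (1), put $\lambda=\om_\phi(t)$ and
$$
\Phi_x(y)=\sup_{d(x,z)\leqslant t}\Big(\norm{y-\phi z}-\frac{2\lambda}t\,d(x,z)\Big).
$$
The terms with $d(x,z)\geqslant t/2$ are dominated by the term $z=x$. Therefore $|\Phi_x-\Phi_{x'}|\leqslant\frac{2\lambda}td(x,x')$ when $d(x,x')\leqslant t/2$. Also $\Phi_x(\phi x)\leqslant\lambda$ and $\Phi_x(y)\geqslant\norm{y-\phi x}$, so the minimiser is within $\lambda$ of $\phi x$.

For (2), let $\phi$ be the given map, let $\om$ be a bounded, non-decreasing, subadditive modulus of continuity for it, and put $\Phi_x(y)=\sup_z\big(\norm{y-\phi z}-\om(d(x,z))\big)$. When $x$ is in the domain of $\phi$, this equals $\norm{y-\phi x}$. For (3), use $\Phi_x(y)=\norm{y-x}$.
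\end{proof}

\subsection*{Absorption}
The next property says that a small displacement of a point can record extra data, which may be recovered without knowledge of the original point.

\begin{defi}
A closed convex subset $V$ of a Banach space {\em absorbs} a metric space $D$ if, for all $\delta,\eta>0$, there are a uniformly continuous map $V\times D\maps WV$ and $\gamma>0$ so that $\norm{W(x,k)-x}\leqslant\delta$ and
$$
\norm{W(x,k)-W(x',k')}\leqslant\gamma\;\Rightarrow\; d(k,k')\leqslant\eta
$$
for all $x,x'\in V$ and $k,k'\in D$.
\end{defi}

When $V$ is a Banach space, dilation reduces this to the case $\delta=1$.

\begin{lemme}\label{permanence}
Let $X$, $Y$, $Z$ and $Z'$ be superreflexive spaces.
\begin{enumerate}
\item If $V$ absorbs $D_1$ and $D_2$, it absorbs $D_1\times D_2$. So, if $V$ absorbs $B_Z$, it absorbs every bounded subset of every power $Z^n$.
\item If $V$ absorbs $B_Z$ and $Z'$ coarsely embeds into $Z$, then $V$ absorbs $B_{Z'}$.
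\item If $X$ absorbs $D$ and is coarsely equivalent to $Y$, then $Y$ absorbs $D$.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) Take $W_1,\gamma_1$ for $D_1$ with displacement at most $\delta/2$, and then $W_2,\gamma_2$ for $D_2$ with displacement at most $\min\{\delta/2,\gamma_1/3\}$. Use $W_2(W_1(x,k_1),k_2)$ and $\gamma=\min\{\gamma_2,\gamma_1/3\}$.

(2) By Lemma \ref{centres}, there is a uniformly continuous coarse embedding $Z'\maps fZ$. For large $\Lambda$, the map $k\mapsto f(\Lambda k)$ is $\eta$-injective, and it is bounded on $B_{Z'}$. So it suffices to record $f(\Lambda k)$ with enough precision.

(3) Let $X\maps fY$ and $Y\maps gX$ be uniformly continuous with $gf$ and $fg$ close to the identities. Put $f_\lambda(x)=\lambda f(x/\lambda)$ and define $g_\lambda$ likewise. There is $L$ so that, for all $\lambda>0$, both maps have modulus at most $Lt+L\lambda$ and both composites are within $L\lambda$ of the identity. Given $W,\delta,\gamma$ for $X$, let $W'(y,k)=f_\lambda W(g_\lambda y,k)$. Its displacement is at most $L\delta+2L\lambda$. If two values of $W'$ are within $\lambda$, then applying $g_\lambda$ shows that the corresponding values of $W$ are within $4L\lambda$. Now choose $\delta$ small and then $\lambda$ small with $4L\lambda\leqslant\gamma$.
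\end{proof}

\begin{prop}\label{absorbing}
If $E$ is superreflexive and $1<q<\infty$, then $\ell_q(E)$ absorbs $B_E$. Every space $X$ as in Theorem \ref{main} absorbs $B_X$.
\end{prop}

\begin{proof}
We add to $x$ a unit vector that encodes $k$ and lies beyond the essential support of $x$. The first two steps locate this support in a uniformly continuous way. Let $X$ be uniformly convex and let $\{0\}=X_0\subseteq X_1\subseteq\ldots$ be closed subspaces with dense union.

\smallskip
{\em Step 1. There is a uniformly continuous $X\maps\tau B_X$ so that $x-\tau x\in X_n$ whenever $d(\tau x,X_n)<1$.}
The closed convex sets $X_l+rB_{X_{l+1}}$, $r\geqslant0$, are linearly ordered by inclusion. If $\norm x\leqslant1$, put $C_x=\{0\}$. Otherwise, let $l$ be largest with $d(x,X_l)\geqslant1$ and choose $r$ so that $C_x=X_l+rB_{X_{l+1}}$ is at distance exactly $1$ from $x$. Let $c_x$ be the point of $C_x$ nearest to $x$ and set $\tau x=x-c_x$. If $\norm x>1$, then $d(\tau x,X_l)=1$ and $c_x\in X_{l+1}$, which gives the stated property.

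For uniform continuity, suppose $C_x\subseteq C_{x'}$. If $\norm{x'}\leqslant1$, then $c_x=c_{x'}=0$. If not, $C_{x'}$ is at distance $1$ from $x'$ and contains $c_x$ and $c_{x'}$, both within $1+\norm{x-x'}$ of $x'$. So $\norm{c_x-c_{x'}}$ is small with $\norm{x-x'}$ by uniform convexity.

\smallskip
{\em Step 2.} Let $\Delta\subseteq\ell_1(\N)$ be the set of probability vectors. For $0<\theta\leqslant1$ and non-negative $a\in\ell_1$, set
$$
(T_\theta a)_n=\min\Big\{\theta,\sum_{i\geqslant n}a_i\Big\}-\min\Big\{\theta,\sum_{i>n}a_i\Big\}.
$$
Increasing $a_j$ by $h$ raises the $j$th entry by at most $h$, leaves the later entries alone, and can only lower the earlier ones. Since the sum of the entries does not decrease, $T_\theta$ is $2$-Lipschitz. Moreover, $\theta^{-1}T_\theta$ maps $\Delta$ into itself, and $(T_\theta a)_n>0$ implies $\sum_{i>n}a_i<\theta$.

Let $0<\gamma<1$. Suppose we have a uniformly continuous $B_X\maps u\Delta$, a number $\theta$ and an increasing sequence $N(n)$ so that
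\begin{equation}\label{tail}
\sum_{i>n}u(z)_i<\theta\;\Rightarrow\; d(z,X_{N(n)})\leqslant\gamma .
\end{equation}
Then $p=\theta^{-1}T_\theta u\tau\colon X\to\Delta$ is uniformly continuous and, by Step 1, $p(x)_n>0$ implies $d(x,X_{N(n)})\leqslant\gamma$. We shall take
$$
W(x,k)=x+m(p(x),k)
$$
for a uniformly continuous map $m$ into $B_X$. Assume $\norm{W(x,k)-W(x',k')}\leqslant\gamma$ and write $m,m'$ for the two added vectors. By symmetry, we may suppose that $n=\min\operatorname{supp}p(x')\geqslant\min\operatorname{supp}p(x)$. Then $x$ and $x'$ are both within $\gamma$ of $X_{N(n)}$, whence
\begin{equation}\label{markers}
d(m-m',X_{N(n)})\leqslant3\gamma .
\end{equation}

\smallskip
{\em Step 3.} Let $X=\ell_q(E)$ with $E\neq\{0\}$ uniformly convex. The ball of $E$ uniformly embeds into the sphere of $E\oplus_qE$, and $\ell_q(E\oplus_qE)$ is isometric to $X$. So it is enough to show that $X$ always absorbs the sphere $S_E$. Let $X_n$ be the sum of the first $n$ copies of $E$ and set
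$$
u(z)=\big(1-\norm z^q,\norm{z_1}^q,\norm{z_2}^q,\ldots\big),\qquad m(p,k)=\big(p_0^{1/q}k,\,p_1^{1/q}k,\ldots\big).
$$
Then \eqref{tail} holds with $\theta=\gamma^q$ and $N(n)=n$. Deleting the first $n$ entries leaves $m'$ unchanged. So \eqref{markers} gives $\norm{c\otimes k-c'\otimes k'}\leqslant3\gamma$ for some non-negative $c,c'\in\ell_q$ with $\norm{c'}=1$. Hence $\norm{c-c'}\leqslant3\gamma$ and $\norm{k-k'}\leqslant6\gamma$. This proves the first assertion and settles case (b).

\smallskip
{\em Step 4.} Let $X$ satisfy (a). Then $X$ is separable and we take the $X_n$ finite-dimensional. By the Mazur map, $B_X$ uniformly embeds into $B_{\ell_1}$. Following this by $a\mapsto(1-\norm a,a_0^+,a_0^-,a_1^+,\ldots)$, we obtain a uniform embedding $B_X\maps u\Delta$. Choose $\theta$ so that $\norm{uz-uz'}\leqslant3\theta$ implies $\norm{z-z'}\leqslant\gamma/2$. For each $n$, the set of $z$ with $\sum_{i>n}u(z)_i<\theta$ is a finite union of sets of diameter at most $\gamma/2$. Thus \eqref{tail} holds for suitable $N(n)$.

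Let $U\subseteq X$ be the closed span of an unconditional basic sequence. It has a uniformly convex and uniformly smooth norm $|\cdot|$ for which the basis is $1$-unconditional \cite[Section 1.f]{LT}, and we may assume $\norm\cdot\leqslant|\cdot|\leqslant L\norm\cdot$. By \cite[Section 2]{OS}, for every such norm there is a support preserving uniform homeomorphism $F$ of the unit sphere of $\ell_1$ onto that of $(U,|\cdot|)$. Note that $u$, $L$ and $F$ do not depend on $\gamma$. Let $Q_M$ be the projection of $U$ onto the coordinates beyond $M$.

The set $\{z\in U:|z|\leqslant2,\ d(z,X_{N(n)})\leqslant3\gamma\}$ is a finite union of sets of $\norm\cdot$-diameter at most $7\gamma$. So there is an increasing sequence $M(n)$ with $|Q_{M(n)}z|\leqslant8L\gamma$ on this set. Fix an injection $\sigma\colon\N^2\to\N$ with $\sigma(i,j)>M(i)$. With $(e_l)$ the unit vectors of $\ell_1$, put
$$
m(p,k)=F\Big(\sum_{i,j}p_i\,u(k)_j\,e_{\sigma(i,j)}\Big).
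$$
In the situation of \eqref{markers}, let $Q=Q_{M(n)}$. Then $Qm'=m'$ and so $|Qm-m'|\leqslant8L\gamma$. Hence $\frac12|m+Qm|\geqslant|Qm|\geqslant1-8L\gamma$. By uniform convexity, $|m-Qm|$ and thus also $|m-m'|$ are bounded by a function of $\gamma$ alone that tends to $0$ with $\gamma$. Applying $F^{-1}$ and summing over $i$, we get such a bound for $\norm{uk-uk'}$, and therefore for $\norm{k-k'}$.
\end{proof}

\subsection*{Embeddings}
We call $A\subseteq V$ {\em thin} if, for every $\delta>0$, there is a uniformly continuous $V\maps\iota V$ with $\norm{\iota-\id}_\infty\leqslant\delta$ and $d(\iota V,A)>0$. This is the uniform counterpart of a $Z$-set.

\begin{lemme}\label{baire}
Suppose $V$ absorbs $B_Z$, where $Z\neq\{0\}$ is superreflexive, and let $M\maps fV$ be a uniformly continuous map on a metric space. Assume that, for every $\eta>0$, there is a uniformly continuous $\eta$-injective $M\maps uZ$ with
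\begin{equation}\label{fibres}
\sup\big\{\norm{uz-uz'}:\norm{fz-fz'}\leqslant R\big\}<\infty\quad\text{for all }R.
\end{equation}
Then $f$ is a uniform limit of uniform embeddings $M\to V$ with thin image.
\end{lemme}

\begin{proof}
The uniformly continuous maps $M\to V$ that are close to $f$ form a complete metric space. Let $\mathcal G_\eta$ consist of its $\eta$-injective elements. Let $\mathcal H_\eta$ consist of those $j$ for which $d(\iota V,jM)>0$ for some uniformly continuous $V\maps\iota V$ within $\eta$ of the identity. These sets are open, so by the Baire category theorem it suffices to show that they are dense. Fix $j$ in the space.

As $V$ absorbs a two-point space $\{0,1\}$, there is $W$ of arbitrarily small displacement for which $W(V,0)$ and $W(V,1)$ are a positive distance apart. Then $W(j(\cdot),0)$ belongs to $\mathcal H_\eta$, with $\iota=W(\cdot,1)$.

For $\mathcal G_\eta$, take $u$ as in the statement and $\alpha>0$ so that $\norm{uz-uz'}\leqslant2\alpha$ implies $d(z,z')\leqslant\eta$. Pick $z_v\in j^{-1}(v)$ for each $v\in jM$. Condition \eqref{fibres} also holds for $j$, so Lemma \ref{centres}(1) applies to $v\mapsto u(z_v)$. It gives a uniformly continuous $jM\maps sZ$ for which $h=u-sj$ is bounded. Let $\delta$ be small, with $\om_s(3\delta)\leqslant\alpha$. Take $W$ and $\gamma\leqslant\delta$ for the bounded set $hM$, with displacement $\delta$ and precision $\alpha$, and put $j'(z)=W(jz,hz)$. If $\norm{j'z-j'z'}\leqslant\gamma$, then $\norm{hz-hz'}\leqslant\alpha$ and $\norm{jz-jz'}\leqslant3\delta$, whereby $\norm{uz-uz'}\leqslant2\alpha$. So $j'\in\mathcal G_\eta$ and $\norm{j'-j}_\infty\leqslant\delta$.
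\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
By Lemma \ref{centres}, the given map is close to a uniformly continuous coarse embedding $f$. For large $\Lambda$, the map $u(z)=f(\Lambda z)$ is $\eta$-injective. It satisfies \eqref{fibres}, because a bound on $\norm{fz-fz'}$ gives a bound on $\norm{z-z'}$. Now apply Proposition \ref{absorbing} and Lemma \ref{baire} with $V=Z=E$.
\end{proof}

\subsection*{Homeomorphisms}

\begin{defi}
A uniformly continuous map $M\maps fM'$ between metric spaces is an {\em $\eps$-equivalence} if there are a uniformly continuous $M'\maps gM$ and a homotopy $(\alpha_t)$ from $\id_M$ to $gf$ so that
$$
d(fgy,y)\leqslant\eps\quad\text{and}\quad d(f\alpha_tx,fx)\leqslant\eps\qquad\text{for all }x,y,t.
$$
\end{defi}

Both errors are measured in $M'$, so $f$ may be far from injective even when $\eps$ is tiny. The next proposition lets us reverse the direction of an equivalence while making the errors as small as we please.

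\begin{prop}\label{inversion}
Let $V$ and $V'$ be closed convex subsets of an infinite-dimensional uniformly convex space $Z$, both absorbing $B_Z$, and let $V\maps fV'$ be an $\eps$-equivalence, $\eps>0$. Then, for every $\eps'>0$, there is an $\eps'$-equivalence $V'\maps hV$ with $\norm{fh-\id}_\infty\leqslant35\eps$.
\end{prop}

We first derive the remaining theorems from it.

\begin{proof}[Proof of Theorems \ref{main} and \ref{stable}]
The space $Y$ is superreflexive, and we may assume $X\neq\{0\}$. For Theorem \ref{main}, let $V=X$, $V'=Y$ and $Z=X\oplus Y$. Both $V$ and $V'$ absorb $B_Z$ by Proposition \ref{absorbing} and Lemma \ref{permanence}.

For Theorem \ref{stable}, let $V=X\times B$, $V'=Y\times B$ and $Z=X\oplus Y\oplus\ell_2(X)$. The space $\ell_2(X)$ satisfies (b) and so absorbs $B$. Using $W((1-\delta)x,k)$ in place of $W(x,k)$, we see that $B$ absorbs itself. By Lemma \ref{permanence} it absorbs $B_Z$, and hence so do $V$ and $V'$.

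Give $Z$ a uniformly convex norm. In both cases, it remains to show that every coarse equivalence $V\to V'$ is close to a uniform homeomorphism. By Lemma \ref{centres}, it and its coarse inverse are close to uniformly continuous maps $h_0$ and $g$. The straight line homotopy from $\id_V$ to $gh_0$ shows that $h_0$ is an $\eps_0$-equivalence for some $0<\eps_0<\infty$.

Given an $\eps_n$-equivalence $h_n$, choose $0<\eps_{n+1}\leqslant\eps_n/2$ with $\om_{h_n}(35\eps_{n+1})\leqslant\eps_n$. Proposition \ref{inversion} provides an $\eps_{n+1}$-equivalence $h_{n+1}$ in the opposite direction with $\norm{h_nh_{n+1}-\id}_\infty\leqslant35\eps_n$. Then
$$
\norm{h_{n+2}-h_n}_\infty\leqslant\norm{h_{n+2}-h_nh_{n+1}h_{n+2}}_\infty+\norm{h_nh_{n+1}h_{n+2}-h_n}_\infty\leqslant36\eps_n .
$$
So $(h_{2n})$ and $(h_{2n+1})$ converge uniformly to uniformly continuous maps $V\maps FV'$ and $V'\maps GV$. In the limit, $FG=\id$ and $GF=\id$, and $F$ is close to $h_0$.

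The last sentence of each theorem follows, since uniform homeomorphisms between convex sets and the projections along $B$ are coarse equivalences.
\end{proof}

Proposition \ref{inversion} will be proved in two parts. Lemma \ref{swindle} constructs $h$ on the product of $V'$ with a bounded convex set, while the following lemma removes the extra factor.

\begin{lemme}\label{factor}
Let $V$ be a closed convex subset of a uniformly convex space $Z\neq\{0\}$ and suppose $V$ absorbs $B_Z$. Let $K\subseteq Z^n$ be non-empty, closed, bounded and convex. For every $\eps>0$, there is $V\maps\chi K$ so that $x\mapsto(x,\chi x)$ is a $4\eps$-equivalence from $V$ to $V\times K$.
\end{lemme}

\begin{proof}
We may assume that $0\in K$ and that $\norm k\leqslant R$ on $K$. Apply Lemma \ref{baire} to the projection $V\times K\to V$, with $u$ the inclusion into $Z^{n+1}$. We get a uniform embedding $V\times K\maps jV$ with thin image $A$ and $\norm{j(x,k)-x}\leqslant\eps$. Write $j^{-1}=(\xi,\chi_0)$. By Lemma \ref{centres}, $\chi_0$ and $\xi-\id$ have uniformly continuous extensions $V\maps{\chi_0}K$ and $V\maps h\eps B_Z$. Extend $\xi$ by $\xi x=P_V(x+hx)$, so that $\norm{\xi x-x}\leqslant2\eps$. Then $rx=j(\xi x,\chi_0x)$ defines a uniformly continuous retraction of $V$ onto $A$, moving points by at most $3\eps$.

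Choose $0<\delta_0\leqslant\eps$ with $\om_{\chi_0}(\delta_0)\leqslant\eps$. Inductively choose uniformly continuous $V\maps{\jmath_i}V$ and $0<\delta_{i+1}\leqslant\delta_i/4$ so that
$$
\norm{\jmath_i-\id}_\infty\leqslant\delta_i,\qquad d(\jmath_iV,A)\geqslant2\delta_{i+1},\qquad d(x,A)\leqslant\delta_{i+1}\Rightarrow\norm{rx-x}\leqslant\delta_i/2 .
$$
For $s=i+t$ with $i\in\N$ and $0\leqslant t\leqslant1$, put
$$
\iota_s=\big((1-t)\id+t\jmath_{i+2}\big)\circ\jmath_{i+1}\circ\big((1-t)\jmath_i+t\,\id\big).
$$
The definitions agree at integers, and $\iota_sx$ is uniformly continuous in $(x,s)$ for bounded $s$. Moreover,
\begin{equation}\label{push}
\norm{\iota_sx-x}\leqslant2\delta_{\lfloor s\rfloor}\quad\text{and}\quad d(\iota_sx,A)\geqslant\delta_{\lfloor s\rfloor+2}.
\end{equation}

Fix an integer $m\geqslant\max\{2,8R/\eps\}$. Let $\lambda\colon[0,\infty[\,\to[1,m]$ be the non-increasing function with $\lambda(\delta_i)=i$ for $1\leqslant i\leqslant m$ that is affine between these points. Define
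$$
\ell(x)=\lambda(d(x,A))\qquad\text{and}\qquad\chi x=\frac{\ell(x)}m\,\chi_0x .
$$
Since $\chi j(x,k)=k$, the map $(\id,\chi)\circ j$ is within $\eps$ of the identity. It remains to join each $x$ to $a=j(\xi x,\chi x)$ and then to $j(x,\chi x)$ by a path whose points $z$ satisfy $\norm{z-x}\leqslant4\eps$ and $\norm{\chi z-\chi x}\leqslant2\eps$. With $s=\ell(x)$, we concatenate:
\begin{enumerate}
\item[(i)] the segment from $x$ to $\iota_{s+3}x$;
\item[(ii)] the image under $\iota_{s+3}$ of the segment from $x$ to $rx$;
\item[(iii)] the path $\iota_{\sigma+3}\,j\big(\xi x,\frac s\sigma\chi_0x\big)$, where $\sigma$ runs affinely from $s$ to $m$;
\item[(iv)] the segment from $\iota_{m+3}a$ to $a$;
\item[(v)] the image under $j(\cdot,\chi x)$ of the segment from $\xi x$ to $x$.
\end{enumerate}
This is uniformly continuous in $x$ and the time parameter, and $\norm{z-x}\leqslant3\eps+2\delta_4\leqslant4\eps$ throughout.

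To estimate $\chi z$, let $i=\lfloor s\rfloor$. On (i) and (ii) we have $\ell(z)\leqslant i+5$. This is trivial if $i=m$, and otherwise follows from \eqref{push} and $d(x,A)>\delta_{i+1}$. If $i=1$, we conclude that $\norm{\chi z}+\norm{\chi x}\leqslant8R/m\leqslant\eps$. If $i\geqslant2$, then $d(x,A)\leqslant\delta_i$, so $z$ is within $\delta_{i-1}/2+2\delta_{i+3}\leqslant\delta_{i-1}$ of both $x$ and $rx\in A$. Thus $\ell(z)\geqslant i-1$ and $\norm{\chi_0z-\chi_0x}\leqslant\eps$, whence $\norm{\chi z-\chi x}\leqslant\eps+5R/m$.

On (iii), \eqref{push} gives $\delta_{\lfloor\sigma\rfloor+5}\leqslant d(z,A)\leqslant\delta_{\lfloor\sigma\rfloor+2}$, so $|\ell(z)-\sigma|\leqslant5$. Also $\chi_0z$ is within $\eps$ of $\frac s\sigma\chi_0x$. Therefore $\chi z$ is within $\eps+5R/m$ of $\frac\sigma m\cdot\frac s\sigma\chi_0x=\chi x$. On (iv) and (v), $\ell(z)=m$ and $\chi_0z$ is within $\eps$ of $\chi x$.
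\end{proof}

\subsection*{Mapping cylinders}
Quotients will carry the quotient uniformity. So a map on a quotient is uniformly continuous exactly when its composite with the quotient map is. The same test applies to homotopies. Indeed, a homotopy is a uniformly continuous map into the space of paths, with the uniformity of uniform convergence, whose image is uniformly equicontinuous.

A uniformly continuous map $M\maps rA$ of uniform spaces is a {\em collapse} if there are a uniformly continuous section $A\maps iM$ and a homotopy $(H_t)$ from $\id_M$ to $ir$ with $rH_t=r$ and $H_ti=i$ for all $t$. If $A\maps{r'}A'$ is another collapse, with homotopy $H'$, then $r'r$ is a collapse: follow $H_t$ by $iH'_tr$.

The {\em mapping cylinder} $\Cyl(a)$ of a uniformly continuous $C\maps aA$ is the quotient of $A\sqcup(C\times[0,1])$ that identifies $(c,0)$ with $a(c)$. The natural projection $\Cyl(a)\maps\pi A$ is a collapse.

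\begin{lemme}\label{cylinder}
Let $U$ be a closed convex subset of an infinite-dimensional uniformly convex space $Z$. Let $C=U\times N\times J$, where $\emptyset\neq N\subseteq\N$ and $J$ is $\{0\}$ or $[0,1]$. Suppose $M$ is a convex subset of a Banach space, $M\maps rA$ is a collapse with section $i$, and $C\maps aA$ is uniformly continuous. Assume there is a uniformly continuous $M\maps bU$ for which $bia$ is close to the projection $C\to U$.

Then, for every $\delta>0$, there are a closed bounded convex $K\subseteq Z^4$ and a collapse $M\times K\maps{r'}\Cyl(a)$ so that each $\pi r'(m,k)$ equals $r(m')$ for some $m'\in M$ with $\norm{m'-m}\leqslant\delta$.
\end{lemme}

\begin{proof}
As $H_t$ fixes $iA$, the maps $r$, $i$ and $H_t$ extend by the identity on $C\times[0,1]$ to a collapse $\Cyl(ia)\to\Cyl(a)$. We may therefore assume that $A=M$ and $r=\id$, and also that $\delta\leqslant1/4$. In this proof, products have the sum norm.

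Fix a $1$-separated sequence $(u_n)$ in $B_Z$ and define a uniform embedding of $C$ into the convex set $M\times Z\times B_Z\times J$ by
$$
j(v,n,s)=\big(a(v,n,s),v,u_n,s\big).
$$
Since $\om_b(1)<\infty$, for large $R$ the set
$$
\Omega=\big\{(m,e,u,s)\in M\times Z\times B_Z\times J:\norm{e-bm}\leqslant R\big\}
$$
contains the $1$-neighbourhood of $jC$ in that convex set. Let $\Omega\maps pM$ be the projection, so $pj=a$. Put
$$
K=\big\{(t,td):0\leqslant t\leqslant1,\ d\in RB_Z\times B_Z\times J\big\},
$$
which we regard as a subset of $Z^4$.

The formula $((m,e,u,s),t)\mapsto(m,t,t(e-bm,u,s))$ defines a uniformly continuous bijection $\Cyl(p)\to M\times K$. Its inverse is uniformly continuous on $\{t\geqslant\eta\}$ for each $\eta>0$. On $\{t\leqslant2\eta\}$ the inverse lies within any prescribed entourage of the projection to $M$, provided $\eta$ is small. So the bijection is a uniform homeomorphism. We shall collapse $\Cyl(p)$ onto $\Cyl(a)$, with the section $I$ given by $\id_M$ and $j\times\id$.

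For $w=(m,e,u,s)\in\Omega$, let
$$
\rho(w)=\min\Big\{1,\ \delta^{-1}\inf_{n\in N}\norm{w-j(P_Ue,n,s)}\Big\}.
$$
This is uniformly continuous by Lemma \ref{centres}(3). If $\rho(w)<1$, there is exactly one $n\in N$ with $\norm{u-u_n}<\delta$, and we put $\nu w=(P_Ue,n,s)$. The map $\nu$ is uniformly continuous on $\{\rho<1\}$, and $\{\rho=0\}=jC$. For $0\leqslant\lambda\leqslant1$, the point $w_\lambda=\lambda w+(1-\lambda)j\nu w$ lies in $\Omega$. As $P_U$ is constant on the segment from $e$ to $P_Ue$, we have $\nu w_\lambda=\nu w$ and $\rho(w_\lambda)=\lambda\rho(w)$.

Now project the square $[0,1]^2$, with coordinates $(\rho,t)$, radially from the point $(1,2)$ onto $\{\rho=0\}\cup\{t=0\}$. Let $(\rho_\tau,t_\tau)$, $0\leqslant\tau\leqslant1$, be the straight motion from $(\rho,t)$ to its projection. Then $\rho_\tau\leqslant\rho$, with equality if $\rho\in\{0,1\}$. Writing $\rho=\rho(w)$, define on $\Omega\times[0,1]$
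$$
G_\tau(w,t)=\begin{cases}(w_{\rho_\tau/\rho},\,t_\tau)&\text{if }0<\rho<1,\\(w,\,t_\tau)&\text{otherwise.}\end{cases}
$$
Here $w$ moves by $\delta(\rho-\rho_\tau)\leqslant\delta$, which tends to $0$ uniformly as $\rho$ tends to $0$ or $1$. So $G$ is a homotopy. It fixes the set $L=(\Omega\times\{0\})\cup(jC\times[0,1])$ pointwise, $G_1$ maps into $L$, and $G_1G_\tau=G_1$. In particular, $G$ descends to $\Cyl(p)$.

Define $L\maps q\Cyl(a)$ by $q(w,0)=pw$ and $q(jc,t)=(c,t)$. It is uniformly continuous on each of the two pieces of $L$. If $(w,0)$ is near $(jc,t)$, both are near the common point $(jc,0)$. So $q$ is uniformly continuous. Hence $qG_1$ induces a uniformly continuous $\Cyl(p)\maps{r'}\Cyl(a)$, and
$$
r'I=\id,\qquad Ir'=G_1,\qquad r'G_\tau=r',\qquad G_\tau I=I.
$$
Finally, $\pi r'(w,t)$ is within $\delta$ of $pw$.
\end{proof}

\begin{lemme}\label{swindle}
Let $V$ and $V'$ be closed convex subsets of an infinite-dimensional uniformly convex space $Z$ and let $V\maps fV'$ be an $\eps$-equivalence, $\eps>0$. Then there are a closed bounded convex set $K$ in a finite power of $Z$ and a collapse $V'\times K\maps rV$ with $\norm{fr(y,k)-y}\leqslant35\eps$ for all $y,k$.
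\end{lemme}

\begin{proof}
Let $g$ and $\alpha$ be as in the definition of an $\eps$-equivalence and let $\beta$ be the straight line homotopy from $\id_{V'}$ to $fg$. Since $\alpha$ is uniformly continuous, $gf$ is close to $\id_V$. We treat $V$ and $V'$ as disjoint and call $f$, $g$ and the two identities the {\em canonical} maps. Write $\bar z=fz$ for $z\in V$ and $\bar z=z$ for $z\in V'$.

\smallskip
{\em Graphs of spaces.} Let $\Gamma$ be a countable graph in which every vertex and edge is labelled $V$ or $V'$. Its realisation $|\Gamma|$ is built from a copy of $U$ for each vertex labelled $U$ and a copy of $U\times[0,1]$ for each edge labelled $U$, different pieces being at distance $1$. Each end of an edge is then glued to the corresponding vertex by the canonical map. For a vertex $v$ and either label $U$, let $U\maps{i_v}|\Gamma|$ be the canonical map into the piece of $v$.

Define the {\em control map} $|\Gamma|\maps cV'$ by $cz=\bar z$ on the vertex pieces, and affinely on each segment $\{z\}\times[0,1]$ of an edge. It is uniformly continuous, and on such a segment it stays within $\eps$ of $\bar z$.

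Suppose $v$ and $w$ are joined by an edge labelled $U'$, and let $U\maps hU'$ be canonical. As maps on $U$, the maps $i_v$ and $i_vh$ are either equal or homotopic by $\alpha$ or $\beta$. The same holds at $w$, and the edge is a homotopy from $i_vh$ to $i_wh$. Altogether we obtain a homotopy from $i_v$ to $i_w$ so that
\begin{equation}\label{control}
c\text{ stays within }2\eps\text{ of }\bar z\text{ on the track of }z.
\end{equation}
By concatenation, this also holds when $v$ and $w$ are at distance at most $2$ in $\Gamma$. These homotopies are given by finitely many formulas, so any family of them, indexed by $N\subseteq\N$, is a homotopy on $U\times N$.

\smallskip
{\em Two moves.} In a {\em growth} move from $\Gamma$ to $\Gamma'$, we attach to vertices $v_n$ of $\Gamma$, $n\in N$, new edges ending in new vertices, all with the same label $U$. Then $|\Gamma'|=\Cyl(a)$, where $a(z,n)=i_{v_n}z$. Let $\pi'$ be the identity of this cylinder.

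In a {\em slide}, $\Gamma$ and $\Gamma'$ are both obtained from a graph $\Gamma^0$ by adding edges indexed by $N$, all with the same label $U$. We require each end of the $n$th edge in $\Gamma$ to be at distance at most $2$ in $\Gamma^0$ from the corresponding end in $\Gamma'$. Let $P$ be obtained by gluing $U\times N\times[0,1]^2$ to $|\Gamma^0|$ along the two vertical sides of the square, using the homotopies above. Then $|\Gamma^0|$ with the bottom sides is $|\Gamma|$, and with the top sides is $|\Gamma'|$. Some homeomorphism of the square carries the union of the left, bottom and right sides onto a single side. It identifies $P$ with $\Cyl(a)$ for a uniformly continuous $U\times N\times[0,1]\maps a|\Gamma|$; the two quotient uniformities agree because they make the same maps uniformly continuous. Symmetrically, $P$ is a mapping cylinder over $|\Gamma'|$, and we let $P\maps{\pi'}|\Gamma'|$ be its projection.

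For either move we thus have two collapses
$$
|\Gamma|\;\overset{\pi}\longleftarrow\;\Cyl(a)\;\overset{\pi'}\longrightarrow\;|\Gamma'| .
$$
Let $c,c'$ be the control maps. By \eqref{control}, $c\pi$ and $c'\pi'$ are within $2\eps$ of $\bar z$ on the part of the cylinder with $U$-coordinate $z$. Elsewhere they agree. So $\norm{c\pi-c'\pi'}_\infty\leqslant4\eps$.

Say that $\Gamma$ is {\em $L$-good} if there are a closed bounded convex $K$ in a finite power of $Z$ and a collapse $V'\times K\maps r|\Gamma|$ with $\norm{cr(y,k)-y}\leqslant L\eps$ for all $y,k$. We claim that $\Gamma'$ is then $(L+5)$-good. Let $i$ be the section of $r$. The $V'$-coordinate of $ia(z,\cdot)$ is within $(L+2)\eps$ of $\bar z$. So Lemma \ref{cylinder} applies to $M=V'\times K$, with $b(y,k)=y$ if $U=V'$ and $b(y,k)=gy$ if $U=V$. Use it with $\delta$ so small that $\om_{cr}(\delta)\leqslant\eps$. The resulting collapse $\pi'r'$ proves the claim.

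\smallskip
{\em The swindle.} Take vertices $x_0,x_1,\ldots$ labelled $V$ and $y_0,y_1,\ldots$ labelled $V'$. Join them by edges $e_n$ ($n\geqslant1$) labelled $V$ and $d_n$ ($n\geqslant0$) labelled $V'$, in four ways:
$$
\begin{array}{c|cccc}
&\Gamma_1&\Gamma_2&\Gamma_3&\Gamma_4\\\hline
e_n&[y_0,x_{n-1}]&[y_0,y_n]&[y_0,y_n]&[x_0,x_n]\\
d_n&[x_n,y_{n+1}]&[x_n,y_{n+1}]&[x_n,y_n]&[x_n,y_n]
\end{array}
$$
The single vertex $y_0$ is $0$-good. Two growth moves turn it into $\Gamma_1$: first add the $e_n$ with their ends $x_{n-1}$, and then the $d_n$ with their ends $y_{n+1}$. We reach $\Gamma_2$ by sliding one end of $e_n$ along $d_{n-1}$. We reach $\Gamma_3$ by sliding one end of $d_n$ along $e_{n+1}$ and then, if $n\geqslant1$, along $e_n$. We reach $\Gamma_4$ by sliding the ends of $e_n$ along $d_0$ and $d_n$. Hence $\Gamma_4$ is $25$-good.

But $\Gamma_4$ also arises from the single vertex $x_0$ by two growth moves. Composing with the two cylinder projections, we find that $x_0$ is $35$-good. Its realisation is $V$ and its control map is $f$, so the lemma follows.
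\end{proof}

\begin{proof}[Proof of Proposition \ref{inversion}]
Let $V'\times K\maps rV$ be the collapse of Lemma \ref{swindle}, with section $i$ and homotopy $H$. Choose $\delta>0$ with $\om_r(\delta)\leqslant\eps'$. By Lemma \ref{factor}, there is a $\delta$-equivalence $\sigma=(\id,\chi)$ from $V'$ to $V'\times K$, witnessed by some map $j$ and homotopy $\alpha$. Put $h=r\sigma$. Then $\norm{fh-\id}_\infty\leqslant35\eps$.

The map $hji=r(\sigma j)i$ is within $\eps'$ of $ri=\id_V$. Following $\alpha_t$ by $jH_t\sigma$ gives a homotopy from $\id_{V'}$ to $jih$. Here $h\alpha_t$ is within $\eps'$ of $h$, while $hjH_t\sigma$ is within $\eps'$ of $rH_t\sigma=h$. So $h$ is an $\eps'$-equivalence.
\end{proof}

\section{Examples}

\begin{exa}\label{classical}
Let $X$ be a separable infinite-dimensional closed subspace of a superreflexive Banach lattice, which we may take to be separable. The ball of the lattice is uniformly homeomorphic to that of $\ell_2$ by \cite{OS,chaatit}, and $X$ contains an unconditional basic sequence by \cite[Theorem 1.c.9]{LT}. Thus $X$ satisfies (a). This covers the infinite-dimensional subspaces of $L_p[0,1]$, $1<p<\infty$, and all superreflexive spaces with an unconditional basis, such as the $2$-convexified Tsirelson space.

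The Schatten classes $S_p$, $1<p<\infty$, also satisfy (a), since they contain $\ell_p$ and the non-commutative Mazur maps are uniformly continuous on balls \cite{raynaud}. Condition (b) holds for $\ell_q(E)$ and $L_q([0,1];E)$, $1<q<\infty$, with $E$ any non-zero superreflexive space.
\end{exa}

\begin{exa}
Superreflexivity cannot be omitted from case (b) of Theorem \ref{main} or from Theorem \ref{stable}. A. Naor \cite{naor} constructed a map $X_0\maps\psi Y_0$ between Banach spaces that has $\om(\psi)<\infty$ but is close to no uniformly continuous map. The shear $(x,y)\mapsto(x,y+\psi x)$ is a coarse equivalence of $X_0\oplus Y_0$ with the same defect. Let it act on the first summand of $X=\ell_2(X_0\oplus Y_0)$. We obtain a coarse equivalence of a space isometric to $\ell_2(X)$ that is close to no uniformly continuous map, and the same is true of its product with $\id_B$.
\end{exa}

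We also record what Lemma \ref{centres} says about the separation ratio $\mathcal R(\phi)=\kappa(\phi)/\om(\phi)$ of \cite{separation} and its supremum $\mathcal{CR}(X,E)$ over all maps $X\maps\phi E$. A. Das \cite{das} has shown that $\mathcal{CR}(X,E)$ takes arbitrarily large finite values. This does not happen for uniformly convex targets that contain their squares.

\begin{prop}
Let $E$ be uniformly convex and suppose $E\oplus E$ embeds isomorphically into $E$. If $\mathcal{CR}(X,E)>2$, then $X$ embeds into $E$ by a map that is both a uniform and a coarse embedding, and so $\mathcal{CR}(X,E)=\infty$.
\end{prop}

\begin{proof}
Choose $\phi$ and $t>0$ with $2\om_\phi(t)<\kappa(\phi)$. Lemma \ref{centres}(1) gives a uniformly continuous $f$ with $\kappa(f)\geqslant\kappa(\phi)-2\om_\phi(t)>0$. By \cite[Theorem 1.16]{book}, the existence of such a map yields the required embedding when $E$ contains its square.
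\end{proof}

We have not been able to remove the factor $B$ from Theorem \ref{stable} for all superreflexive spaces. Conditions (a) and (b) were used only to show that $X$ absorbs $B_X$, so Theorems \ref{main} and \ref{embed} hold for every infinite-dimensional superreflexive space with that property.

\begin{probl}
Which superreflexive spaces absorb their own unit ball?
\end{probl}

\begin{probl}
Are any two coarsely equivalent superreflexive spaces uniformly homeomorphic?
\end{probl}

\end{document}
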